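# Lower-tail large deviations of the KPZ fixed point and the KPZ equation for general initial data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the lower-tail large deviation rate of the KPZ fixed point and of the KPZ equation, for general initial data and for joint events at several positions and times. The rate is the infimum of $\iint\sigma(\frac14h_x^2-h_t)$ over height functions $h$ compatible with the event, for one convex function $\sigma$ per model. For the fixed point, $\sigma(v)=\frac{4\sqrt3}{5\pi}v_+^{5/2}$. For the equation we obtain the flat and Brownian rate functions in closed form. This answers a question of Corwin and Ghosal.

## 1. Introduction

### Previous results

Corwin and Ghosal [CG, §1.3] asked how the lower-tail rate function of the KPZ equation depends on the initial data. They noted that this was unresolved even for the KPZ fixed point. The best results I know are the following.

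- **KPZ equation.** Tsai [T] found the narrow wedge rate function; see also Cafasso and Claeys [CC]. For general data, [CG] gives an upper bound on the lower tail, with no matching lower bound.
- **KPZ fixed point.** The Tracy–Widom tails give the cubic constants $1/12$ (narrow wedge) and $1/6$ (flat). Quastel and Rodriguez [QR, Theorem 7.6] recently obtained the one-point constant $(1+(1+a)^{-1/2})/12$ for data $-ax^2$, $a\ge0$, and extended it to data $-ax^2+o(x^2)$.
- **Process level.** Das, Dauvergne and Virág [DDV] treated the upper tail of the directed landscape and left the lower tail open. For TASEP, Olla and Tsai [OT] proved non-matching bounds.

### Setting

We treat two kernels $K(x,s;y,t)$, $s<t$, together.

- **Landscape.** $K$ is the directed landscape [DOV], and $\bigoplus_{x\in B}F(x)=\sup_BF$.
- **Equation.** $K(x,s;y,t)=\log\big(2Z(2x,2s;2y,2t)\big)+(t-s)/12$, where $Z$ is the Green's function of $\partial_tZ=\frac12\partial_x^2Z+\xi Z$ and $\xi$ is space-time white noise. Here $\bigoplus_{x\in B}F(x)=\log\int_Be^{F}dx$.

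The initial data may depend on a large parameter $N$. For the landscape it is an upper semicontinuous function $f_N$, and we put
$$H_N(y,t)=\sup_x[f_N(x)+K(x,0;y,t)],\qquad M_N(B)=\sup_Bf_N .$$
This $H_N$ is the KPZ fixed point. For the equation the data is a measure $\mu_N$, and
$$H_N(y,t)=\log\int e^{K(x,0;y,t)}\mu_N(dx),\qquad M_N(B)=\log\mu_N(B).$$

Let $f:\mathbb R\to[-\infty,\infty)$ be upper semicontinuous and not identically $-\infty$. The data has *profile* $f$ if the following hold.

**(I1)** For every bounded open interval $O$,
$$\sup_Of\le\liminf_N N^{-1}M_N(NO)\le\limsup_N N^{-1}M_N(NO)\le\max_{\overline O}f.$$

**(I2)** There are $C_0$ and $\beta\in[0,1)$ with $M_N([j,j+1])\le C_0N+\beta j^2/N$ for all $j\in\mathbb Z$ and all large $N$.

In particular $f(x)\le C_0+\beta x^2$. Flat data has profile $0$; its solution is $H^{\rm fl}(y,t)=\bigoplus_{x\in\mathbb R}K(x,0;y,t)$. The narrow wedge profile is $0$ at the origin and $-\infty$ elsewhere.

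Let $S\subset\mathbb R\times(0,1]$ be a nonempty compact set with finitely many distinct time coordinates, and let $g:S\to\mathbb R$ be continuous. Define
$$\sigma(v)=\inf_{W,T\ge1}\ -\frac1{WT}\log P\big(H^{\rm fl}(y,T)\le-vT\ \text{ for all }y\in[0,W]\big).\tag{1}$$
Write $v[h]=\frac14h_x^2-h_t$, and set
$$\mathcal I(f,g)=\inf\Big\{\int_0^1\!\!\int_{\mathbb R}\sigma(v[h])\,dx\,dt:\ h(\cdot,0)\ge f,\ \ h\le g\text{ on }S\Big\}.\tag{2}$$
The infimum is over locally Lipschitz $h$ on $\mathbb R\times[0,1]$. We call the integral the *cost* of $h$.

### New results

**Theorem 1.** In both models $\sigma$ is finite, convex and nondecreasing, and it vanishes exactly on $(-\infty,0]$. For initial data with profile $f$,
$$\lim_{N\to\infty}\frac1{N^2}\log P\big(H_N(Ny,Nt)\le Ng(y,t)\ \text{ for all }(y,t)\in S\big)=-\mathcal I(f,g).$$

**Theorem 2.** For the landscape, $\sigma(v)=\frac{4\sqrt3}{5\pi}v_+^{5/2}$. Hence, if $f\le C_0+\beta x^2$ with $\beta<1$ and $\mathfrak h$ is the KPZ fixed point started from $sf(x/\sqrt s)$, then
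$$\lim_{s\to\infty}\frac1{s^3}\log P\big(\mathfrak h(\sqrt s\,y,t)\le s\,g(y,t)\text{ on }S\big)=-\frac{4\sqrt3}{5\pi}\,\inf_h\iint\Big(\tfrac14h_x^2-h_t\Big)_+^{5/2},$$
with the infimum as in (2). Moreover, the Airy$_1$ process satisfies
$$\lim_{L\to\infty}-\frac1L\log P(\mathcal A_1\le-s\text{ on }[0,L])\sim\frac{8\sqrt6}{5\pi}s^{5/2}\qquad(s\to\infty).$$

Ferrari and Liu [FL] determined this persistence exponent rigorously for thresholds at least $3/2$. In Section 8 we also recover the constant of [QR] from (2), for all $a>-1$.

Tsai's narrow wedge rate function is
$$\Phi_{\rm KPZ}(\zeta)=\frac4{15\pi^6}\big((1+\pi^2\zeta)^{5/2}-1\big)-\frac{2\zeta}{3\pi^4}-\frac{\zeta^2}{2\pi^2}.$$

**Theorem 3.** Let $\mathcal H(x,t)$ be the Hopf–Cole solution of $\mathcal H_t=\frac12\mathcal H_{xx}+\frac12\mathcal H_x^2+\xi$. For $\zeta>0$,
$$\lim_{t\to\infty}\frac1{t^2}\log P\Big(\mathcal H(0,2t)+\frac t{12}\le-\zeta t\Big)=\begin{cases}-2\Phi_{\rm KPZ}(\zeta)&\text{for flat data},\\ -\Phi_{\rm KPZ}(\zeta)&\text{for two-sided Brownian data}.\end{cases}$$

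For the equation I do not have a closed form for $\sigma$ beyond (1).

### Method

The starting point is the observation of Corwin and Quastel [CQ] that solutions of the stochastic heat equation driven by one noise satisfy the FKG inequality. They used it to bound the tails of one solution by products of tails of two simpler pieces. We use a large number of pieces, one for each small space-time box, and show that the resulting bound is sharp.

The matching upper bound uses log-concavity of the joint distribution functions of $K$. This lets us replace an arbitrary height function by a smooth one without lowering its probability.

Box decompositions were used for volume-order deviations of first passage percolation in [BGS, Ve]. The exponent $5/2$ appears in the Bethe ansatz computation of Derrida and Lebowitz [DL] for TASEP on a ring. The reflection argument and the self-similar ansatz of Section 8 adapt ideas from weak-noise physics [SM, KMS].

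## 2. Known inputs and tail estimates

**(K1)** [DOV, AKQ, AJRS]. $K$ is continuous, and $K(x,s;y,t)=\bigoplus_z[K(x,s;z,r)+K(z,r;y,t)]$ for $s<r<t$. Its restrictions to non-overlapping time intervals are independent. The law of
$$\tilde K(x,s;y,t)=K(x,s;y,t)+\frac{(y-x)^2}{t-s}$$
is invariant under translations, reflections of space and time, and shears $(x,s)\mapsto(x+ws,s)$. At fixed times, for $x\le x'$ and $y\le y'$,
$$K(x;y)+K(x';y')\ge K(x;y')+K(x';y).$$
For the landscape, $q^{-1}K(q^2x,q^3s;q^2y,q^3t)$ has the law of $K$ for every $q>0$.

**(K2)** For $\zeta>0$, $t^{-2}\log P(K(0,0;0,t)\le-\zeta t)\to-\Phi(\zeta)$. Here $\Phi(\zeta)=\zeta^3/12$ for the landscape, by the GUE Tracy–Widom tail [RRV], and $\Phi=\Phi_{\rm KPZ}$ for the equation [T, Theorem 1.1]. In both cases $\Phi>0$, and $\Phi(\zeta)/\zeta^2\to\infty$ as $\zeta\to\infty$.

**(K3)** For $t\ge1$ and $\lambda>0$,
$$P\Big(\sup_{|y|\le t^{2/3}}K(0,0;y,t)\ge\lambda t^{1/3}\Big)\le Ce^{-c\lambda^{3/2}},\qquad P\Big(\inf_{|y|\le t^{2/3}}K(0,0;y,t)\le-\lambda t^{1/3}\Big)\le Ce^{-c\lambda^{5/2}}.$$
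For the equation this is [CGH, Propositions 4.1 and 4.2]. For the landscape it follows by scaling, since $t^{-1/3}K(0,0;t^{2/3}y,t)$ for the equation converges to the parabolic Airy$_2$ process [QS, Vi].

**(K4)** [DOV]. Rescaled Brownian last passage percolation converges in law to the landscape, uniformly on compact sets. Its geodesic between two fixed points converges uniformly to the continuous landscape geodesic.

For a deterministic set $\mathcal T\subset[0,N]$ of at most $N+2$ times, let
$$G_N=\Big\{\tilde K(x,s;y,t)\le\sqrt{N+|x|+|y|}\ \text{ for all }x,y\in\mathbb R,\ s,t\in\mathcal T,\ t-s\ge1\Big\}.$$
In each use, $\mathcal T$ consists of $0$ and the times at which we cut the kernel.

**Lemma 4.**

(a) $P(G_N)\to1$, uniformly in $\mathcal T$.

(b) $P\big(\inf_{x,y\in[0,1]}K(x,0;y,2)\le-\lambda\big)\le Ce^{-c\lambda^{5/2}}$.

(c) Fix $\varepsilon,\Lambda>0$ and $B\ge1$. If $\eta$ is small enough, then for all large $N$, all $t\in[\eta N,B\eta N]$, and every probability measure $\nu$ on $\{|x-y|\le B\eta N\}$,
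$$P\Big(\int K(x,0;y,t)\,\nu(dx,dy)\le-\varepsilon N\Big)\le e^{-\Lambda N^2}.$$

*Proof.* (a) On $[0,1]^2$ we have $K(x;y)\le K(0;y)+K(x;1)-K(0;1)$. By (K3) and the symmetries, the supremum of $\tilde K$ over any unit square exceeds $\lambda N^{1/3}$ with probability at most $Ce^{-c\lambda^{3/2}}$. Sum over unit squares and pairs of times.

(b) By (K1) and Jensen's inequality, the infimum is at least
$$\int_0^1\Big[\inf_xK(x,0;z,1)+\inf_yK(z,1;y,2)\Big]dz.$$
By (K3), the negative part $U_z$ of the integrand satisfies $Ee^{cU_z^{5/2}}\le C$. By Jensen's inequality, so does $\int_0^1U_z\,dz$.

(c) Assume $B^2\eta\le\varepsilon/3$. The event then implies $\int(-\tilde K-\varepsilon N/3)_+\,d\nu\ge1$. Each $\tilde K(x,0;y,t)$ has the law of $K_0=K(0,0;0,t)$. By Markov's inequality, Cauchy–Schwarz, (K2) and (K3), the probability is at most
$$\|K_0\|_2\,P(K_0\le-\varepsilon N/3)^{1/2}\le CN^{1/3}\exp\Big(-\tfrac14\eta^2N^2\,\Phi\big(\tfrac{\varepsilon}{3B\eta}\big)\Big).$$
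Finally, $\eta^2\Phi(\varepsilon/(3B\eta))\to\infty$ as $\eta\to0$. ∎

Consider a chain $(x_0,s_0),\dots,(x_r,s_r)$ with $r\le3$, whose times lie in $\mathcal T$ and are at least $1$ apart. Let $D=\sum|x_i-x_{i-1}|$. On $G_N$, Cauchy–Schwarz gives
$$\sum_iK(x_{i-1},s_{i-1};x_i,s_i)\le-D^2/N+3\sqrt{N+2|x_r|+2D}.\tag{3}$$
Hence, for fixed $b\ge0$ and an endpoint $x_r=O(N)$, the $\bigoplus$ over all such chains with $D\ge bN$ is at most $-b^2N+o(N)$.

We also use repeatedly that splitting a $\bigoplus$ into $n$ parts bounds it by the largest part plus $\log n$.

## 3. Three inequalities

A *box variable* is $\bigoplus_{x\in I}\bigoplus_{y\in J}[K(x,s;y,t)-u(y-x)]$, with $I,J$ compact intervals. In both models, point values of $K$ and box variables are joint limits in law of their analogues in Gaussian path models.

**Landscape.** Use (K4). The weight of a path is a constant plus a nonnegative linear combination of Brownian increments. The supremum over any deterministic family of paths is an increasing limit of maxima over finite subfamilies.

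**Equation.** Condition $e^K$ on the normalized integrals $\xi_c$ of the noise over the dyadic squares $c$ of side $2^{-n}$ in $[-n,n]^2$, in the coordinates of $K$. (Compare [QRV].) Projecting the chaos expansion shows that the conditional expectation equals
$$\frac{e^{(t-s)/12-(y-x)^2/(t-s)}}{\sqrt{\pi(t-s)}}\;E_\omega\exp\Big(\sum_c\ell_c(\omega)\xi_c-\tfrac12\sum_c\ell_c(\omega)^2\Big).$$
Here $\omega$ is a Brownian bridge from $(x,s)$ to $(y,t)$ with variance parameter $1/2$, and $\ell_c(\omega)\ge0$ is proportional to the time its graph spends in $c$. Martingale convergence gives the required convergence as $n\to\infty$.

Thus, in both approximations, the free energy of any deterministic family of paths is a **nondecreasing convex** function of finitely many independent Gaussians, or a limit of such functions.

Call a variable *increasing* if it is built from values of $K$ and deterministic terms by sums, suprema and $\log\int\exp$ against deterministic measures. Call an event *decreasing* if it is a countable intersection of events $\{F\le r\}$ with $F$ increasing. Examples are $G_N$ and the event in Theorem 1.

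**Lemma 5.**

(a) (FKG) Decreasing events satisfy $P(E\cap E')\ge P(E)P(E')$.

(b) For box variables $Q_1,\dots,Q_k$, the function $F(r)=P(Q_j\le r_j\text{ for all }j)$ is log-concave on $\mathbb R^k$.

*Proof.* (a) Independent variables are associated, and association is preserved by nondecreasing maps and limits in law [EPW]. So the values of $K$ are associated. By continuity of $K$, increasing variables are iterated limits of nondecreasing functions of finitely many values, so they are associated too.

(b) For convex functions $Q_j$ of a Gaussian vector $\xi$, the set $\{(\xi,r):Q_j(\xi)\le r_j\ \forall j\}$ is convex. So their joint distribution function is log-concave by Prékopa's theorem [P]. The property passes to limits in law. Indeed, for $\varepsilon>0$ the portmanteau theorem gives
$$F(\theta r+(1-\theta)r'+\varepsilon\mathbf 1)\ge\limsup_nF_n(r+\varepsilon\mathbf 1)^\theta F_n(r'+\varepsilon\mathbf 1)^{1-\theta}\ge F(r)^\theta F(r')^{1-\theta}.$$
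Let $\varepsilon\downarrow0$. ∎

For a time slab $[s,s+T]$, an interval $I$ and a slope $u$, put
$$K_u(x,y)=K(x,s;y,s+T)-u(y-x)-u^2T/4,$$
$$X(I,u)=\bigoplus_{x\in I}\bigoplus_{y\in I}K_u(x,y),\qquad Y(I,u)=\sup_{y\in I}\bigoplus_{x\in\mathbb R}K_u(x,y).$$
By shear invariance, $K_u(x,y-uT/2)$ has the law of $K_0(x,y)$ as a process. Therefore
$$Y(I,u)\overset d=Y(I,0),\qquad X(I,u)\text{ stochastically dominates }X(I',0)\text{ if }|I'|=|I|-|u|T/2>0.\tag{4}$$

The next lemma reverses the FKG inequality for separated boxes.

**Lemma 6.** Fix $A,V\ge1$ and let $b=V+1$. Let $T$ be large, depending only on $A$ and $V$. In one slab, take finitely many intervals $I_j$ of length $AT$ at mutual distances greater than $4bT$. If $|u_j|\le V$ and $r_j\ge-VT$, then
$$P\big(X(I_j,u_j)\le r_j\ \forall j\big)\le\prod_j2P\big(X(I_j,u_j)\le r_j+1\big).$$

*Proof.* Take $s=0$, and let $X_j^n$ be the analogue of $X(I_j,u_j)$ in the $n$th approximation. Let $X_j^{\rm in}$ be the contribution of paths that stay within distance $2bT$ of $I_j$, and $X_j^{\rm out}$ that of the other paths. For large $n$ the $X_j^{\rm in}$ are independent, and
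$$X_j^{\rm in}\le X_j^n\le\max(X_j^{\rm in},X_j^{\rm out})+\log2.$$
We claim that $P(X_j^{\rm out}\le-VT)\ge\frac12$ for large $n$. Given this, independence and association yield
$$P(X_j^n\le r_j+\tfrac14\ \forall j)\le\prod_jP(X_j^{\rm in}\le r_j+\tfrac14)\le\prod_j2P(X_j^n\le r_j+1).$$
The lemma follows as $n\to\infty$.

For the equation, the tilt by $u_j$ gives the Brownian path the drift $-u_j/2$. So $Ee^{X_j^{\rm out}}\le2ATe^{T/12-b^2T}$, and Markov's inequality proves the claim.

For the landscape, consider exits to the right; the other side is symmetric. Let $z=\max I_j+bT$. By (K4), scaling and Lemma 4(a), the following hold with probability close to $1$ when $T$, and then $n$, are large:

- the geodesic from $(z,0)$ to $(z,T)$ stays within $bT/2$ of $z$, and $K^n(z,0;z,T)\ge-\sqrt T$;
- for $x\in I_j$, both $K^n(x,0;z,T)$ and $K^n(z,0;x,T)$ are at most $-(z-x)^2/T+O(\sqrt T)$.

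A path from $x\in I_j$ to $y\in I_j$ that exits to the right must meet this geodesic. Exchanging the two paths at a meeting point shows that its weight is at most
$$K^n(x,0;z,T)+K^n(z,0;y,T)-K^n(z,0;z,T).$$
Both $z-x$ and $z-y$ are at least $bT$, their sum bounds $|y-x|$, and $-d^2/T+Vd\le-bT$ for $d\ge bT$. So the tilted weight is at most $-2bT+O(\sqrt T)<-VT$. ∎

## 4. The cost of one box

**Proposition 7.** The function $\sigma$ is finite, convex, nondecreasing and zero on $(-\infty,0]$. Fix $V,\gamma>0$. For all large $A$, and then all large $T$, uniformly in $|I|=AT$ and $|u|,|v|\le V$,
$$P(Y(I,u)\le-vT)\ge e^{-AT^2(\sigma(v)+\gamma)},\tag{5}$$
$$P(X(I,u)\le-vT+1)\le e^{-AT^2(\sigma(v)-\gamma)}.\tag{6}$$

*Proof.* Clearly $\sigma$ is nonnegative and nondecreasing. On $G_T$, (3) gives $H^{\rm fl}(\cdot,T)\le o(T)$ on $[0,T]$, so $\sigma(v)=0$ for $v<0$. Below, $b=|v|+1$.

*Step 1: $\sigma(v)<\infty$.* By (K2), for large $T$ each pair $(x,y)$ has $P(\tilde K(x,0;y,T)<-bT)>0$. By continuity, the same bound holds with positive probability throughout some deterministic neighbourhood of $(x,y)$.

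By compactness and FKG, with positive probability $G_T$ holds and $\tilde K\le-bT$ on $[-bT,bT]\times[0,1]$. By (3), we then have $H^{\rm fl}(\cdot,T)\le-bT+o(T)\le-vT$ on $[0,1]$.

*Step 2: for $v'>v$,*
$$\limsup_{T\to\infty}-T^{-2}\log P\big(Y([0,AT],0)\le-vT\big)\le(A+2b)\sigma(v').$$
Fix $W,\tau\ge1$, and let $p=P(H^{\rm fl}(\cdot,\tau)\le-v'\tau\text{ on }[0,W])$. Choose times $s_0<\dots<s_n=T$ with spacing $\tau$ and $s_0\in[1,1+\tau)$. Cover $J=[-bT,(A+b)T]$ by $m=\lceil(A+2b)T/W\rceil$ intervals $I$ of length $W$. By FKG, with probability at least $\frac12p^{mn}$, the event $G_T$ holds and $Y(I,0)\le-v'\tau$ for every $I$ in every slab $[s_k,s_{k+1}]$.

On this event, decompose $H^{\rm fl}(y,T)$, $y\in[0,AT]$, according to the positions at the times $s_k$. By (3), $H^{\rm fl}(\cdot,s_0)\le o(T)$ on $J$. So the part with all positions in $J$ is at most $o(T)-nv'\tau=-v'T+o(T)$.

For each $k$, the part with position outside $J$ at time $s_k$ is at most $-b^2T+o(T)$, again by (3). Hence $H^{\rm fl}(y,T)\le-vT$ for large $T$. Now optimize over $W$ and $\tau$.

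*Step 3: for $v'<v$ and $A>2b$,*
$$\liminf_{T\to\infty}-T^{-2}\log P\big(X([0,AT],0)\le-vT\big)\ge(A-2b)\sigma(v').$$
Take $X=X([0,AT],0)$ in the slab $[1,T+1]$, and work on $\{X\le-vT\}\cap G_{T+2}$. Decompose $H^{\rm fl}(y,T+2)$, $y\in[bT,(A-b)T]$, according to the positions at times $1$ and $T+1$.

By (3), the part with both positions in $[0,AT]$ is at most $X+o(T)$, and the rest is at most $-b^2T+o(T)$. So $H^{\rm fl}(y,T+2)\le-v'(T+2)$. By FKG and (1),
$$\tfrac12P(X\le-vT)\le e^{-(A-2b)T(T+2)\sigma(v')}.$$

*Step 4: convexity.* Define
$$\bar\sigma(v)=\limsup_{A\to\infty}\limsup_{T\to\infty}-\frac1{AT^2}\log P\big(X([0,AT],0)\le-vT\big).$$
This function is convex by Lemma 5(b). Since $X\le Y+\log(AT)$, Steps 2 and 3 give $\sigma(v-\varepsilon)\le\bar\sigma(v)\le\sigma(v+\varepsilon)$ for all $v$ and all $\varepsilon>0$. So $\bar\sigma$ is finite, hence continuous, and therefore $\sigma=\bar\sigma$.

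Finally, apply Steps 2 and 3 on a fine finite grid of values of $v$. Monotonicity in $v$, continuity of $\sigma$ and (4) then give (5) and (6). ∎

## 5. The variational problem

Since $\sigma$ is convex and nondecreasing, the cost is a convex functional of $h$.

**Lemma 8.**

(a) There is $R_0$ with $S\subset[-R_0,R_0]\times(0,1]$ such that, for $R\ge R_0$ and $\theta\ge0$, the value $\mathcal I(f,g+\theta)$ is unchanged if $\mathbb R$ is replaced by $[-R,R]$ throughout (2).

(b) The map $\theta\mapsto\mathcal I(f,g+\theta)$ is finite and continuous on $\mathbb R$.

(c) For $0<\lambda\le1$, the cost of $\lambda h(x,t_0+\lambda t)$ on $[-R,R]\times[0,1]$ is at most the cost of $h$ on $[-R,R]\times[t_0,t_0+\lambda]$.

*Proof.* (a) Choose $\beta'\in(\beta,1)$ and put
$$U=C_0+\frac{\beta x^2}{1-\beta t},\qquad U'=-C'+\frac{\beta'x^2}{1-\beta't},$$
with $C'$ so large that $U'\le g$ on $S$. Then $v[U]=v[U']=0$ and $U(\cdot,0)\ge f$. For large $R_0$ we have $U'>U$ on $|x|\ge R_0$.

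Given $h$ admissible on $[-R,R]\times[0,1]$, the function $\max(\min(h,U),U')$, extended by $U'$, is admissible on $\mathbb R\times[0,1]$. Its gradient agrees almost everywhere with that of $h$, $U$ or $U'$, so its cost is no larger. The converse follows by restriction.

(b) Applying this construction to $U-C''t$, with $C''$ large, shows finiteness for every $g$. The map is convex, hence continuous.

(c) The rescaling multiplies $v[h]$ by $\lambda^2$ and area by $\lambda^{-1}$. By convexity, $\sigma(\lambda^2v)\le\lambda^2\sigma(v)$. ∎

Let $E_N$ denote the event in Theorem 1.

## 6. The lower bound on $P(E_N)$

Fix $\varepsilon>0$ and a large $R$. Take a near-minimizer for $\mathcal I(f,g-4\varepsilon)$, add $2\varepsilon$, and mollify a Lipschitz extension of its restriction to $[-R-1,R+1]\times[0,1]$. The mollified gradients converge boundedly almost everywhere. We obtain a smooth $h$ on this rectangle with
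$$h(\cdot,0)\ge f+\varepsilon,\qquad h\le g-\varepsilon\text{ on }S,\qquad\text{cost}(h)\le\mathcal I(f,g-4\varepsilon)+\varepsilon.$$
Let $V$ bound $|h_x|$, $|h_t|$ and $|v[h]|+1$. Put $b=V+1$ and $\hat h(x,t)=Nh(x/N,t/N)$. Fix $\gamma\in(0,1)$, then $A$ as in Proposition 7, then a small $\delta$.

Choose $0=t_0<\dots<t_m=1$ with gaps in $[\delta/2,\delta]$, including all times of $S$. Put $s_0=1$ and $s_k=Nt_k$ for $k\ge1$. In each slab $[s_k,s_{k+1}]$, of length $T$, cover $J=[-RN,RN]$ by consecutive intervals $I$ of length $AT$. Let $u_I$ and $v_I$ be the values of $h_x$ and $v[h]$ at $N^{-1}(\min I,s_k)$.

Let $F_N$ be the intersection of $G_N$ with all the events $\{Y(I,u_I)\le-(v_I+\gamma)T\}$. By FKG, (5) and convergence of Riemann sums,
$$\liminf_NN^{-2}\log P(F_N)\ge-\int_0^1\!\!\int_{-R}^R\big(\sigma(v[h]+\gamma)+\gamma\big)\,dx\,dt-o_{\delta\to0}(1).\tag{7}$$
We show that $F_N\subset E_N$ for large $N$.

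*The first unit of time.* Cover $[-R,R]$ by finitely many small intervals. Choose them, and $\theta>0$, so that $h(\cdot,0)$ oscillates by at most $\varepsilon/2$ on their closed $\theta$-neighbourhoods.

Let $x\in J$. By (I1) and $G_N$, starting points within $\theta N$ of $x$ contribute at most $\hat h(x,0)-\varepsilon N/2+o(N)$ to $H_N(x,1)$. By (I2) and $G_N$, the other starting points contribute at most $-\theta^2N^2/2$. Hence $H_N(\cdot,1)\le\hat h(\cdot,1)$ on $J$.

*One slab.* We claim that for $y\in J$,
$$\bigoplus_{x\in J}\big[\hat h(x,s_k)+K(x,s_k;y,s_{k+1})\big]-\hat h(y,s_{k+1})\le0.\tag{8}$$
Let $y\in I$. If $|x-y|\le bT$ and $\delta$ is small, Taylor's theorem gives
$$\hat h(y,s_{k+1})-\hat h(x,s_k)\ge u_I(y-x)+(u_I^2/4-v_I-\gamma/2)T.$$
So these $x$ contribute at most $-\gamma T/2$ to the left side of (8).

If $d=|x-y|>bT$, then on $G_N$ the corresponding term is at most $Vd+VT-d^2/T+o(N)\le-T+o(N)$. This proves (8).

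*Conclusion.* For $(y,t)\in S$, decompose $H_N(Ny,Nt)$ according to the positions at the times $s_k$. By induction using (8), the part with all positions in $J$ is at most $Nh(y,t)\le N(g(y,t)-\varepsilon)$.

Each remaining part consists of chains from $(z,0)$, through $(x,s_k)$ with $|x|>RN$, to $(Ny,Nt)$. Such a chain has $D\ge(R-|y|)N$ and $|z|\le D+N|y|$. By (I2) and (3), these chains contribute at most $-\frac12(1-\beta)(R-|y|)^2N$, once $R$ is large in terms of $C_0$, $\beta$ and $S$. For large $R$ this is below $N(\min g-1)$.

Thus $F_N\subset E_N$. In (7), let $\delta$, $\gamma$ and $\varepsilon$ tend to zero in that order. Lemma 8(b) gives
$$\liminf_NN^{-2}\log P(E_N)\ge-\mathcal I(f,g).$$

## 7. The upper bound on $P(E_N)$

Fix $\varepsilon\in(0,1)$, $\Lambda>0$ and $R\ge R_0$. Let $M\ge\max(\max_{[-R,R]}f,\max_S|g|)$. Let $t_*$ be the smallest time in $S$, and put $B=5/t_*$. Choose $\eta$ so small that:

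- Lemma 4(c) applies, and $B\eta(M+1)\le\varepsilon$;
- $g$ varies by at most $\varepsilon/2$ between points of $S$ at equal times and distance at most $\eta$.

Let $\delta=1/m<\eta/4$, where the integer $m$ is chosen in Step 4 independently of $N$, and put $T=\delta N$. By FKG, $P(E_N)\le2P(E_N\cap G_N)$ for large $N$.

**Step 1: recording the height.** Let $C_i=[i,i+1]$. For integers $|i|,|j|\le(R+1)N$ define
$$H^*(i,k)=\bigoplus_{y\in C_i}H_N(y,kT)\qquad(1\le k\le m),$$
$$Q(i,j,k)=\bigoplus_{x\in C_i}\bigoplus_{y\in C_j}K(x,kT+2;y,(k+1)T)\qquad(1\le k<m).$$
On $G_N$ all $H^*(i,k)$ are finite. Let $a(i,k)$ be the integer part of the truncation of $H^*(i,k)$ to $[-MN,MN]$. The array $a$ takes at most $e^{O(N\log N)}$ values.

We claim that on $E_N\cap G_N$, outside an event of probability $O(N)e^{-\Lambda N^2}$,
$$Q(i,j,k)\le a(j,k+1)-a(i,k)+2N^{0.9}\quad\text{for all }i,j,k,\tag{9}$$
$$a(i,k)\ge N(f(x)-2\varepsilon)\quad\text{if }|x|\le R,\ |i/N-x|\le\eta,\ \eta\le k\delta\le3\eta,\tag{10}$$
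$$a(i,k)\le N(g(y,t)+2\varepsilon)\quad\text{if }(y,t)\in S,\ |i/N-y|\le\eta,\ \tfrac32\eta\le t-k\delta\le B\eta.\tag{11}$$

By Lemma 4(b), outside probability $O(N)e^{-cN^{2.25}}$ we have $K(x,kT;y,kT+2)\ge-N^{0.9}$ for all $x,y\in C_i$ and all $i,k$. Then
$$H_N(\cdot,kT+2)\ge H^*(i,k)-N^{0.9}\quad\text{on }C_i.\tag{12}$$
By composition, $Q(i,j,k)\le H^*(j,k+1)-H^*(i,k)+N^{0.9}$. On $G_N$ we also have $Q(i,j,k)\le N^{0.9}$. After truncation, a difference is at least the minimum of $0$ and the original difference. This proves (9).

For (10), cover $[-R,R]$ by finitely many open intervals $O$ of length $\eta$. Let $x\in O$ with $f(x)>-\infty$. There is a deterministic probability measure $\nu_O$ on $NO$ such that
$$H^*(i,k)\ge M_N(NO)-1+\int_{C_i}\!\int K(z,0;y,kT)\,\nu_O(dz)\,dy.$$
For the landscape, take a point mass at a near-maximizer of $f_N$. For the equation, normalize $\mu_N|_{NO}$ and use Jensen's inequality. Now (I1) and $O(N)$ applications of Lemma 4(c) give (10).

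For (11), fix a finite $\eta$-net of each time slice of $S$, and let $(y',t)$ be a net point within $\eta$ of $(y,t)$. By (12) and Jensen's inequality,
$$Ng(y',t)\ge H_N(Ny',Nt)\ge H^*(i,k)-N^{0.9}+\int_{C_i}K(x,kT+2;Ny',Nt)\,dx.$$
Another $O(N)$ applications of Lemma 4(c) give (11).

From now on $a$ is a *deterministic* array with $|a|\le MN+1$ that satisfies (10) and (11). Let $D_a$ be the event (9). We have shown that
$$P(E_N)\le O(N)e^{-\Lambda N^2}+e^{O(N\log N)}\max_aP(D_a).\tag{13}$$

**Step 2: smoothing by log-concavity.** Let $\chi$ be a smooth probability density supported in $[-\eta/4,\eta/4]^2$. On $[-R-\frac12,R+\frac12]\times[\eta,1-\eta]$ define
$$\varphi(x,t)=\frac1N\iint a\big(\lfloor N(x+x')\rfloor,\lfloor(t+t')/\delta\rfloor\big)\,\chi(x',t')\,dx'dt'.$$
Then $|\varphi|\le M+1$. The first and second derivatives of $\varphi$ are bounded in terms of $M$ and $\chi$ only.

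At lattice points,
$$N\varphi(i/N,k\delta)=\sum_{i',k'}\theta_{i'k'}\,a(i+i',k+k'),$$
where the probability weights $\theta_{i'k'}$ do not depend on $(i,k)$.

Let $\mathcal J$ be the set of $(i,j,k)$ with $|i|,|j|\le RN+1$ and $[k\delta,(k+1)\delta]\subset[\eta,1-\eta]$. Let $F$ be the joint distribution function of $(Q(i,j,k))_{\mathcal J}$. For each shift with $\theta_{i'k'}>0$, translation invariance gives
$$F\Big(\big(a(j+i',k+k'+1)-a(i+i',k+k')+2N^{0.9}\big)_{\mathcal J}\Big)\ge P(D_a).$$
By Lemma 5(b), the same bound holds at the $\theta$-average of these vectors. That is, $P(D_a)\le P(D_\varphi)$, where
$$D_\varphi=\Big\{Q(i,j,k)\le N\varphi\big(\tfrac jN,(k+1)\delta\big)-N\varphi\big(\tfrac iN,k\delta\big)+2N^{0.9}\ \text{ on }\mathcal J\Big\}.$$

**Step 3: the cost of $\varphi$.** By (10), $\varphi(\cdot,2\eta)\ge f-2\varepsilon$ on $[-R,R]$. By (11), $\varphi(y,t')\le g(y,t)+2\varepsilon$ whenever $(y,t)\in S$ and $2\eta\le t-t'\le4\eta/t_*$.

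Put $\lambda=1-4\eta/t_*$. For $t\in[t_*,1]$, the time $t'=2\eta+\lambda t$ lies in this range. Also $(1-\lambda)|\varphi|\le\varepsilon$. So $\lambda\varphi(x,2\eta+\lambda t)+3\varepsilon$ is admissible for $(f,g+6\varepsilon)$ on $[-R,R]\times[0,1]$. By Lemma 8(a) and (c),
$$\int_\eta^{1-\eta}\!\!\int_{-R}^R\sigma(v[\varphi])\,dx\,dt\ge\mathcal I(f,g+6\varepsilon).\tag{14}$$

**Step 4: the probability of $D_\varphi$.** Choose $V$ bounding $|\varphi_x|$ and $|v[\varphi]|+1$, independently of $a$, $\delta$ and $N$. Put $b=V+1$. Fix $\gamma\in(0,1)$ and then a large $A$.

Consider each slab $[kT+2,(k+1)T]$ occurring in $\mathcal J$; its length is $T'=T-2$. In it, place as many intervals $I\subset[-RN,RN]$ of length $AT'$ as possible, with left endpoints spaced $(A+5b)T$ apart. Let $u_I$ and $v_I$ be the values of $\varphi_x$ and $v[\varphi]$ at $(\min I/N,k\delta)$.

Split $X(I,u_I)$ into $O(N^2)$ pairs of unit cells. On $D_\varphi$, Taylor's theorem gives
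$$X(I,u_I)\le-v_IT'+C(A+1)^2\delta T+o(N)\le-(v_I-\gamma)T',$$
provided $\delta$ is small and $N$ is large. Different slabs are independent. Lemma 6 and (6) therefore give
$$P(D_\varphi)\le\prod_{k,I}2\exp\big(-AT'^2(\sigma(v_I-\gamma)-\gamma)\big).$$

The number of factors is bounded as $N\to\infty$. The sum $\sum_{k,I}(A+5b)\delta^2\sigma(v_I)$ is a Riemann sum for the integral in (14). Its error tends to $0$ with $\delta$, uniformly in $a$ and $N$, by the derivative bounds on $\varphi$. Choosing $\gamma$ small, then $A$ large, then $\delta$ small, we get
$$\max_aP(D_a)\le\exp\big(-N^2(\mathcal I(f,g+6\varepsilon)-\varepsilon)\big)$$
for large $N$.

Insert this in (13), and let $\varepsilon\to0$ and $\Lambda\to\infty$. Lemma 8(b) gives
$$\limsup_NN^{-2}\log P(E_N)\le-\mathcal I(f,g).$$

To finish Theorem 1, suppose $\sigma(v)=0$ for some $v>0$. Then $h=-vt$ has zero cost, so the narrow wedge rate $\Phi(v)$ vanishes. This contradicts (K2). ∎

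## 8. Explicit rates

In this section $S=\{(0,1)\}$ and $g=-\zeta<0$. By Theorem 1 and (K2), the narrow wedge profile has rate $\Phi(\zeta)$.

### Flat data

We claim that in both models
$$\mathcal I(0,-\zeta)=2\Phi(\zeta).\tag{15}$$
Consider locally Lipschitz $h$ on $\mathbb R\times[-1,1]$ with $h(0,-1)\ge\zeta$ and $h(0,1)\le-\zeta$. The map $h\mapsto\frac12(h(2x,2t-1)-\zeta)$ turns this into the narrow wedge problem and divides the cost by $4$. So the infimum of the cost is $4\Phi(\zeta)$.

The reflection $h\mapsto-h(x,-t)$ preserves the cost and the constraints. By convexity we may average $h$ with its reflection, so it suffices to consider $h$ odd in $t$. Such an $h$ vanishes at $t=0$. Its restriction to $t\ge0$ is admissible for the flat problem and has half the cost.

Conversely, if $h$ is admissible for the flat problem, then $\min(h,0)$ is admissible, costs no more, and vanishes at $t=0$. Its odd extension has twice its cost. This proves (15).

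### Proof of Theorem 3

Initial height $\mathcal H_0$ corresponds to $\mu(dx)=e^{\mathcal H_0(2x)}dx$, for which $H_N(0,N)=\mathcal H(0,2N)+N/12$. The flat case follows from Theorem 1 and (15).

Now let $\mathcal H_0$ be a two-sided Brownian motion independent of $\xi$. Outside an event of probability $e^{-cN^3}$, $\mu$ dominates $e^{-1}\mathbf 1_{[0,N^{-3}]}dx$. These deterministic measures have the narrow wedge profile. Monotonicity in the initial data and Theorem 1 give the upper bound.

For the lower bound, let
$$b_N(x)=N^{3/4}+\frac{x^2}{2N}-N^{1/4}\min(|x|,N^{9/8}).$$
Without the last term, the event $\{\mathcal H_0(2x)\le b_N(x)\ \forall x\}$ has probability tending to $1$. The last term has squared Cameron–Martin norm $O(N^{13/8})$. So the event has probability at least $e^{-O(N^{13/8})}=e^{-o(N^2)}$.

The measures $e^{b_N}dx$ also have the narrow wedge profile. Independence, monotonicity and Theorem 1 give the lower bound. ∎

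### Proof of Theorem 2

**The exponent.** By landscape scaling, the probability in (1) is the same for $(W,T,v)$ and $(q^2W,q^3T,q^{-2}v)$. By (5), the infimum in (1) is approached with $W$ and $T$ both tending to infinity. Hence $\sigma(q^{-2}v)\le q^{-5}\sigma(v)$ for every $q>0$. Applying this also with $1/q$ gives equality. So $\sigma(v)=c_*v_+^{5/2}$ for some $c_*>0$.

**The constant.** We solve (2) for $f=-ax^2$, $a>-1$. Define $\kappa>-1$ by $2(1+\kappa)=(1+a)^{-1/2}$, and put
$$\tau=\frac6{3+2\kappa},\qquad q(p)=p(1+\kappa p).$$
Parametrize $t\in[0,1)$ by $p\in(0,1]$ through $1-t=\tau\int_0^pq$, so that $\dot p=-1/(\tau q)$. Set
$$h(x,t)=\alpha x^2-\zeta(1-p),\qquad\alpha=\frac{3q'}{2\tau q^2},\qquad r=\Big(\frac{4\tau\zeta q^3}3\Big)^{1/2}.$$
At $t=0$ we have $p=1$ and $\alpha=1-\frac1{4(1+\kappa)^2}=-a$, so $h(\cdot,0)=f$. Using $q'^2-2qq''=1$, one computes
$$v[h]=\frac\zeta{\tau q}\Big(1-\frac{x^2}{r^2}\Big),\qquad\dot r=-\alpha r.$$
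Since $\int_{-1}^1(1-z^2)^{5/2}dz=5\pi/16$, the cost of $h$ on $\mathbb R\times[0,1)$ is
$$\mathcal C=c_*\frac{5\pi}{16}\int_0^1\Big(\frac\zeta{\tau q}\Big)^{5/2}r\,\tau q\,dp=c_*\frac{5\pi}{8\sqrt3}\frac{\zeta^3}\tau.$$

On $[-R,R]\times[0,1]$, the smooth functions $\lambda h(x,\lambda t)$ satisfy the constraints up to an error that vanishes as $\lambda\uparrow1$. By Lemma 8, $\mathcal I(f,-\zeta)\le\mathcal C$.

For the converse, let $\rho=\sigma'(v[h])$. This is a constant multiple of $r^{-1}(1-x^2/r^2)_+^{3/2}$, so $\rho_t=(\alpha x\rho)_x$. For any admissible $\psi$, convexity gives
$$\sigma(v[\psi])\ge\sigma(v[h])-\rho\,(\partial_t-\alpha x\partial_x)(\psi-h).$$
Integrating over $\mathbb R\times[0,t]$, with $t<1$,
$$\text{cost}(\psi)\ge\int_0^t\!\!\int\sigma(v[h])+\int\rho\,(\psi-h)\Big|_{\text{time }0}dx-\int\rho\,(\psi-h)\Big|_{\text{time }t}dx.$$
The second term is nonnegative. As $t\to1$, $\rho$ keeps its mass and concentrates at $0$. Also $h\to-\zeta$ uniformly on the support of $\rho$, because $\alpha r^2=2\zeta qq'\to0$. So the last integral converges to a positive multiple of $\psi(0,1)+\zeta\le0$. Hence $\mathcal I(f,-\zeta)=\mathcal C$.

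For $a=0$ we have $\tau=3$, and (15) gives $\mathcal C=\zeta^3/6$. Therefore
$$c_*=\frac{4\sqrt3}{5\pi}.$$
The statement about $\mathfrak h$ is Theorem 1 with $f_N(x)=Nf(x/N)$ and $N=s^{3/2}$, after landscape scaling.

For general $a>-1$ the same computation gives
$$\mathcal I(-ax^2,-\zeta)=\frac{1+(1+a)^{-1/2}}{12}\,\zeta^3.$$
For $a\ge0$ this is the constant that [QR] derived from the KP equation, which provides an independent check.

**Persistence.** By FKG and subadditivity, the limit
$$k(T)=\lim_{W\to\infty}-\frac1W\log P\big(H^{\rm fl}(\cdot,T)\le-T\text{ on }[0,W]\big)$$
exists and equals the infimum over $W\ge1$. By (1) and (5), $k(T)/T\to\sigma(1)=c_*$.

The Airy$_1$ process is given by $H^{\rm fl}(y,T)\overset d=(2T)^{1/3}\mathcal A_1((2T)^{-2/3}y)$. So its persistence exponent at level $-s$, with $s=2^{-1/3}T^{2/3}$, equals
$$(2T)^{2/3}k(T)\sim2^{3/2}c_*s^{5/2}=\frac{8\sqrt6}{5\pi}s^{5/2}.\qquad∎$$
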